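\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\m{\mathfrak m}
\def\cH{\mathcal H}
\def\T{\mathcal T}
\def\ls{\lesssim}

\begin{document}

\title{Mass Flux and the Volume of Small Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a noncollapsed $\RCD$ space without boundary, the volume ratio of balls of radius $r$ differs from $1$ by $O(r^2)$ in the mean. In particular, every Alexandrov space without boundary has locally finite mm-curvature in the sense of Kapovitch, Lytchak and Petrunin. We also bound the total defect of dihedral angle along the singular set. The proof compares the missing volume with a mass flux built from mean curvatures and the angle defects of two-dimensional slices.
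\end{abstract}

\maketitle

\section{Introduction}

On a Riemannian $n$-manifold, the scalar curvature $R$ gives the first correction to the volume of a small ball:
$$ \operatorname{vol} B_r(x)=\omega_n r^n\Big(1-\frac{R(x)}{6(n+2)}\,r^2+O(r^4)\Big), $$
where $\omega_n$ is the volume of the Euclidean unit ball. Kapovitch, Lytchak and Petrunin \cite{KLP} used this expansion to approach curvature on singular spaces. On an $n$-dimensional metric space they considered the deviation measures
$$ \mathrm v_r=\Big(1-\frac{\cH^n(B_r(x))}{\omega_n r^n}\Big)\,\cH^n . $$
The space has \emph{locally finite mm-curvature} if $r^{-2}\mathrm v_r$ stays locally bounded as $r\to0$. They proved this for Alexandrov surfaces without boundary. In higher dimensions they obtained $\mathrm v_r=O(r)$ on Alexandrov spaces, and left the control of mm-curvature as an open question \cite[Section 8]{KLP}. Bru\`e, Mondino and Semola \cite{BMS} later proved $\mathrm v_r=o(r)$ on all noncollapsed $\RCD$ spaces without boundary.

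For smooth manifolds, more is known about the limit $r=0$, that is, about $\int R$. Petrunin \cite{Pet1} bounded this integral under a lower bound on sectional curvature. Naber \cite[Conjecture 2.18]{Naber} conjectured a bound under lower bounds on Ricci curvature and volume. For recent proofs, see \cite{JL} in the K\"ahler case, \cite{Y3} in dimension three, and \cite{Y1,Y2} in general; the volume bound cannot be dropped \cite{HZ,Xu}. A bound on $\int R$ does not by itself control $\mathrm v_r$ for $r>0$, since Ricci-flat manifolds can have $\mathrm v_r\ne0$. Nor does it apply to spaces that are not limits of manifolds. We do not use these results.

In this paper, we establish the quadratic bound at all scales, with no smoothness assumption.

\begin{thm}\label{thm-main}
Let $(X,d,\cH^n)$ be an $\RCD(-(n-1),n)$ space without boundary, $n\ge3$, and suppose $\cH^n(B_1(p))\ge v>0$. Then, for all $0<r\le1$,
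\be\label{eq-main}
\int_{B_1(p)}\Big|1-\frac{\cH^n(B_r(x))}{\omega_n r^n}\Big|\,d\cH^n(x)\le C(n,v)\,r^2 .
\ee
In particular, $X$ has locally finite mm-curvature.
\end{thm}

Some comments on the statement are in order.

\begin{remark}
The theorem applies to all Alexandrov spaces without boundary \cite{Pet2,ZZ}, hence to all convex hypersurfaces, and to all noncollapsed Ricci limit spaces.
\end{remark}

\begin{remark}
The round sphere shows that the power $r^2$ is optimal. The left side of \eqref{eq-main} has order $r$ on a half-space, and also on the product of $\R^{n-1}$ with a circle of length $r$. Thus neither the boundary nor the volume hypothesis can be removed. We do not prove that $r^{-2}\mathrm v_r$ converges.
\end{remark}

We use the following terminology from \cite{DG2,BNS}.

\begin{definition}
An $\RCD(K,n)$ space with reference measure $\cH^n$ is \emph{without boundary} if none of its tangent cones is a half-space. Its \emph{density} at $x$ is $\Theta(x)=\lim_{r\to0}\cH^n(B_r(x))/(\omega_nr^n)$.
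\end{definition}

Write $C_\beta$ for the flat two-dimensional cone of angle $2\pi\beta$. If $\R^{n-2}\times C_\beta$ is a tangent cone at $x$, then $2\pi(1-\Theta(x))=2\pi(1-\beta)$ is the defect of dihedral angle along its edge. Theorem \ref{thm-main} bounds the total defect.

\begin{thm}\label{thm-angle}
Under the assumptions of Theorem \ref{thm-main},
$$ \int_{B_1(p)}(1-\Theta)\,d\cH^{n-2}\le C(n,v). $$
\end{thm}

For Ricci limits, a Dini estimate of this type is predicted in \cite[Section 2.3]{Naber}, and the limiting scalar curvature measures are studied in \cite{Y2}.

The proof starts from an idea of Miao and Piubello \cite{MP}. They showed that the ADM flux across the boundary of a polyhedron equals, up to quadratic terms, a sum of mean curvatures and angle defects. By slicing, they expressed it through the same quantity in lower dimensions; in dimension three this is the Gauss--Bonnet defect of coordinate planes \cite{Miao19}. We use this description on small balls instead of an asymptotically flat end. In a harmonic chart, the volume deficit is controlled by the linear ADM flux. The quadratic errors in that flux cannot be summed over many scales. Its geometric form, however, does not change at all when the two coordinates along the slices are changed. It can therefore be computed in one chart on a large ball and in a different chart on each small ball. The remaining work is to show that the slicing seldom degenerates.

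Several tools are adapted from earlier work. The transformation theorem, sharp cone splitting, and the use of splitting maps to count balls along an edge come from Cheeger, Jiang and Naber \cite{CJN}; see also \cite{JN,BNS}. Stopping at balls of low density is a device from \cite{ENV}. Volumes were expanded in splitting charts in \cite{BMS}, and Gauss--Bonnet on level sets of harmonic functions is the method of Stern \cite{Stern}.

\section{Bochner mass of harmonic maps}

In this section, we fix notation and prove two estimates for harmonic maps.

\vspace{.2cm}
\noindent{\bf Setting}: $(X,d,m)$ is an $\RCD(-\kappa,n)$ space with $m=\cH^n$ and $\kappa>0$. Each ball $B$ that we consider, of radius $r=r_B$, satisfies $\kappa r^2\le1$ and $m(B)\ge vr^n$. The concentric ball of radius $tr$ is $tB$. If $V_\kappa(r)$ is the volume of an $r$-ball in the model space, then
$$ \theta(x,r)=1-m(B_r(x))/V_\kappa(r) $$
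is nonnegative and nondecreasing in $r$.

\vspace{.2cm}
\noindent{\bf Conventions}: $A\ls A'$ means $A\le CA'$. The constants $c$, $C$ and the large dilation factor $L$ depend only on $n$ and $v$, and may change from line to line. Further dependence is shown by subscripts. We write $\Psi$ for a quantity that tends to $0$ with a parameter $\delta$, all other parameters being fixed.

\vspace{.2cm}
We use the standard theory of these spaces:
\begin{itemize}
\item compactness, volume convergence, and the fact that volume cones are metric cones \cite{DG1,DG2};
\item Poincar\'e and Sobolev inequalities \cite{Raj}, Laplacian comparison \cite{G1}, and cutoff functions with bounded Laplacian \cite{MN};
\item gradient estimates, Green's function bounds, and local $H^{1,2}$ convergence of harmonic functions \cite{Jiang,HS,AH};
\item Bochner's inequality with the Hessian term, and $\tr\Hess=\Delta$ \cite{G2,Han}.
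\end{itemize}

For harmonic functions $f,f'$, define the measure
$$ \nu(f,f')=\tfrac12\Delta\la\nabla f,\nabla f'\ra+2\kappa\la\nabla f,\nabla f'\ra\, m . $$
Bochner's inequality gives
\be\label{eq-bochner}
\nu(f,f)\ge(|\Hess f|^2+\kappa|\nabla f|^2)\,m .
\ee
These measures do not charge sets of zero capacity, and we use quasi-continuous representatives of Sobolev functions. For a harmonic map $f=(f^1,\dots,f^k)$, let $G=G_f$ be the matrix $\la\nabla f^i,\nabla f^j\ra$, let $\nu$ be the matrix $\nu(f^i,f^j)$, and put $\nu_f=\tr\nu$. Positivity and integration by parts give
\be\label{eq-cacc}
\nu_{f+f'}\le2\nu_f+2\nu_{f'},\qquad \int\psi^2d\nu_f\ls\int|\nabla f|^2(|\nabla\psi|^2+\kappa\psi^2)\,dm
\ee
for bounded, compactly supported $\psi\in H^{1,2}$.

Let $G_B$ be the average of $G$ over $B$. We call $f$ \emph{normalized on $B$} if $G_B=I$, and set
$$ a_f(B)=r^{2-n}\tr\big(G_B^{-1}\nu(B)\big). $$
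Suppose $f$ is normalized and $a_f=a_f(B)\le1$. The Poincar\'e inequality gives $\fint_B|G-I|\ls\sqrt{a_f}$. On any fixed smaller concentric ball, the mean value and Sobolev inequalities then give
\be\label{eq-sob}
G\le(1+C\sqrt{a_f})I,\qquad \Big(\fint|G-I|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}{n}}\ls a_f .
\ee
Define
$$ a(B)=\min\{1,\inf_{f:B\to\R^n}a_f(B)\},\qquad b(B)=\min\{1,\inf_{f:B\to\R^{n-2}}a_f(B)\}. $$
Then $\kappa r^2\le b(B)\le a(B)$. By restriction, $a(B')\ls a(B)$ and $b(B')\ls b(B)$ when $B'\subset B$ have comparable radii. We call $f$ \emph{optimal} if it attains the infimum up to a factor $2$.

\begin{lma}\label{lem-mean}
Let $f$ be harmonic on $B_L(x)$. There are matrices $G_r$, $0<r\le1$, which transform like $G$ under linear changes of $f$, such that
$$ c\,r^{2-n}\nu(B_{cr}(x))\le r\p_rG_r\le Cr^{2-n}\nu(B_{Cr}(x)) $$
and, for every constant matrix $M$,
$$ |G_r-M|\ls\fint_{B_{Cr}(x)}|G-M|+\kappa r^2\sup_{B_{Cr}(x)}|G| . $$
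\end{lma}

\begin{proof}
Let $\Gamma$ be the Green's function of $B_L(x)$ with pole $x$. Away from the boundary it is comparable to $d_x^{2-n}$, and $|\nabla\Gamma|\ls d_x^{1-n}$. Choose a smooth convex $F$ with $F=0$ on $[0,1]$ and $F'=1$ on $[2,\infty)$, and put $F_r(t)=r^{2-n}F(r^{n-2}t)$. Then $F_r''(\Gamma)|\nabla\Gamma|^2$ is a probability density, bounded by $Cr^{-n}$ and supported in $B_{Cr}(x)$. Set
$$ G_r=\int\big(F_r''(\Gamma)|\nabla\Gamma|^2+4\kappa F_r(\Gamma)\big)\,G\,dm . $$
This gives the second assertion. Integration by parts gives $r\p_rG_r=2\int r\p_rF_r(\Gamma)\,d\nu$. The function $r\p_rF_r(\Gamma)$ is nonnegative, at most $Cr^{2-n}$, supported in $B_{Cr}(x)$, and at least $cr^{2-n}$ on $B_{cr}(x)$.
\end{proof}

We will measure degeneration by
$$ P_f(x,r)=\int_r^1t^{1-n}\nu_f(B_t(x))\,dt . $$
Suppose $f$ is normalized on $B_L(p)$, $a_f(B_L(p))\le\delta$, $x\in B_1(p)$, and $P_f(x,r)\le\tau$, with $\tau$ and $\delta$ small. Lemma \ref{lem-mean} and the Poincar\'e inequality show that
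\be\label{eq-nondeg}
a_f(B_t(x))\ls\tau+\delta,\qquad |G_{B_t(x)}-I|\ls\sqrt{\tau+\delta}\qquad(r\le t\le L/2).
\ee

By Laplacian comparison, $\pi_y=(n+C\kappa d_y^2)m-\Delta(d_y^2/2)$ is a nonnegative measure. Put
$$ D(y,r)=r^{-n}\pi_y(B_r(y))+\kappa r^2 . $$
Let $\chi$ be a nonincreasing cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The function $I(t)=t^{-n}\int\chi(d_y/t)\,dm$ is a weighted average of volume ratios, and $-tI'(t)=t^{-n}\int\chi(d_y/t)\,d\pi_y+O(\kappa t^2)$. Hence, summing over any dyadic sequence of radii,
\be\label{eq-sumD}
\sum_{r_1\le r\le r_2}D(y,r)\ls\theta(y,4r_2)-\theta(y,r_1)+\kappa r_2^2 .
\ee

The next lemma is a version of sharp cone splitting \cite{CJN}.

\begin{lma}\label{lem-cone}
Given $L$ and $\rho\in(0,1)$, there is $c_*>0$ such that, for every ball $B$ and every $t\in[\rho,1]$, the set
$$ Y=\{y\in LB:\ D(y,10Lr)\le c_*b(B)\} $$
can be covered by $Ct^{3-n}$ balls of radius $tr$. Here $C$ is independent of $\rho$.
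\end{lma}

\begin{proof}
Take $r=1$. For $y\in Y$, solve $\Delta q_y=n$ in $4LB$ with boundary values $d_y^2/2$. The Laplacian of $w=q_y-d_y^2/2\in H_0^{1,2}$ has total variation $\ls c_*b(B)$. Testing with truncations of $w$ and using the Sobolev inequality gives the usual estimate $\|w\|_{W^{1,1}}\ls c_*b(B)$. The gradient of $q_y$ is bounded on $3LB$, and $|\nabla(d_y^2/2)|^2=d_y^2$. Thus $\frac12|\nabla q_y|^2-q_y$ has $L^1$ norm $\ls c_*b(B)$ there.

The measure $\nu^y=\Delta(\frac12|\nabla q_y|^2-q_y)+2\kappa|\nabla q_y|^2m$ is nonnegative by the dimensional Bochner inequality. Testing with a cutoff gives $\nu^y(2LB)\ls c_*b(B)$. The same inequality for $q_y+q_z$, together with the parallelogram law, gives
\be\label{eq-qq}
\nu_{q_y-q_z}(2LB)\le2\nu^y(2LB)+2\nu^z(2LB)\ls c_*b(B).
\ee
So $|\nabla(q_y-q_z)|^2$ is within $C\sqrt{c_*}$ of a constant in $L^1(2LB)$. Averaging over $B_\epsilon(y)$ shows that this constant is $d(y,z)^2+O(\epsilon+\epsilon^{-n}\sqrt{c_*})$. Therefore $y\mapsto\nabla q_y$ maps $Y$ into $L^2(B,m/m(B))$ and preserves distances up to an error that tends to $0$ with $c_*$.

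If the image lies within $\rho/100$ of an affine subspace of dimension $n-3$, the covering follows. Otherwise we can choose $y_0,\dots,y_{n-2}\in Y$ successively so that $f=(q_{y_i}-q_{y_0})_{i\ge1}$ has $G_B\ge c_\rho I$. Then \eqref{eq-qq} gives $a_f(B)\le C_\rho c_*b(B)$, which is impossible for small $c_*$.
\end{proof}

\section{Mass flux in a harmonic chart}

In this section, we define the flux and compare it with the Bochner mass and with the volume deficit. In Sections 3--5, all constants depend only on $n$.

\vspace{.2cm}
\noindent{\bf Assumption}: The balls $B=B_r(x)$ under consideration are \emph{$\delta$-regular}, meaning that
$$ \kappa(r/\delta)^2\le\delta\quad\text{and}\quad\theta(x,r/\delta)\le\delta . $$
A \emph{chart} on $B$ is a harmonic map $U:B\to\R^n$ with $a_U(B)\le\delta$. We keep these names when $\delta$ is replaced by $\Psi$.

\vspace{.2cm}
Every ball in $LB$ is then regular and $\Psi$-close to a Euclidean ball at its own scale, and $a(B)\le\Psi$. We recall the transformation theorem \cite{CJN,BNS}. If $U$ is a chart on $B$, then
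\be\label{eq-transf}
a_U(B')\le\Psi\quad\text{for every ball $B'$ contained in a fixed smaller concentric ball.}
\ee
Indeed, $a_U$ decays quadratically with the radius for Euclidean harmonic maps, so by compactness a fixed small bound passes from each scale to the next. It follows that $G_{B'}$ and $G_{2B'}$ agree up to a factor $1+\Psi$. Moreover $U$, normalized on $B'$, is a $\Psi r_{B'}$-Gromov--Hausdorff approximation there.

Write a chart as $U=(u,w,w')$, where $u$ has $n-2$ components. Let $e_1,\dots,e_n$ be the Gram--Schmidt frame of $\nabla U^1,\dots,\nabla U^n$. For a compactly supported Lipschitz function $\phi$, define
\be\label{eq-flux}
Z=-2\sum_i(\dv e_i)\,e_i,\qquad \m_u(\phi)=-\int\sqrt{\det G_u}\;\la\nabla\phi,Z\ra\,dm .
\ee
Lemma \ref{lem-coord} below shows that this makes sense.

For a smooth metric, $\la Z,e_1\ra=-2H$, where $H$ is the mean curvature of the level sets of $U^1$. By the coarea and Gauss--Bonnet formulas, $\m_u(\phi)$ is twice the integral over all slices $\Sigma=\{u=\mathrm{const}\}$ of $\int_\Sigma\phi K_\Sigma$, plus a term that involves only $u$. This is the form in which we use the sliced mass of \cite{Miao19,MP}.

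\begin{prop}\label{prop-flux}
Let $u:LB\to\R^{n-2}$ be harmonic, with $a_u(LB)\le\delta$ and $\frac12I\le(G_u)_{LB}\le2I$. Then $u$ extends to a chart on $16B$. For $\phi$ supported in $2B$, the number $\m_u(\phi)$ does not depend on the extension. If $0\le\phi\le1$ and $r|\nabla\phi|\le K$, where $K\ge1$, then:
\begin{itemize}
\item[a)] $|\m_u(\phi)|\ls K\big(a(LB)+a_u(LB)\big)r^{n-2}$.
\item[b)] Given $\eta>0$, if $\delta$ is small, there is a chart $V$, normalized on $4B$ and independent of $\phi$, with $a_V(4B)\ls a(LB)+a_u(LB)$ and
$$ \m_u(\phi)\ge c\int\phi\,d\nu_V-K\big(\eta\,a(LB)+C_\eta a_u(LB)\big)r^{n-2}. $$
\end{itemize}
\end{prop}

\begin{prop}\label{prop-vol}
There is $c_0>0$ such that every regular ball satisfies
$$ \int_B\theta(y,c_0r)\,dm(y)\ls a(2B)\,r^n . $$
\end{prop}

We need three lemmas. In each of them $r=1$, $U$ is a chart normalized on $B$, and $B'$ is a fixed smaller concentric ball. We write $a=a_U(B)$ and $h=G-I$, and $\lambda$ is the least eigenvalue of $G$.

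\begin{lma}\label{lem-coord}
Fix an exponent $q$. If $\delta$ is small, the following hold on $B'$.
\begin{itemize}
\item[a)] $\lambda\ge c(1+M)^{-\Psi}$ a.e., where $M$ is the maximal function of $|\Hess U|$. Moreover,
$$ \int|h|^2\lambda^{-q}\,dm\ls\int|h|^2dm+\Psi a\ls a . $$
\item[b)] $U$ is a homeomorphism onto an open set. In the coordinates $x=U$ we have $dm=(\det G)^{-1/2}dx$. Functions in $H^{1,2}$ belong to $W^{1,7/4}$, and $\la\nabla f,\nabla f'\ra=G^{ij}\p_if\,\p_jf'$.
\item[c)] If $f$ is harmonic on $B$ and $\fint_B|\nabla f|^2\le1$, there is $\xi\in\R^n$ with $|\nabla(f-\xi\cdot U)|^2\ls\nu_f(B)+a$.
\end{itemize}
\end{lma}

\begin{proof}
a) By \eqref{eq-transf}, $G_{B_t(y)}\ge ct^\Psi I$. At a Lebesgue point, the Poincar\'e inequality gives $|G(y)-G_{B_t(y)}|\ls tM(y)$. Take $t=c(1+M(y))^{-2}$. Since $M\in L^2$, any fixed power of $\lambda^{-1}$ has bounded integral. By \eqref{eq-sob}, $m\{\lambda<\frac12\}\ls a^{n/(n-2)}$, and H\"older's inequality finishes the proof.

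b) Injectivity follows from \eqref{eq-transf}, used at the scale of the distance between two points. The vector fields
$$ X_i=\sqrt{\det G}\,(G^{-1})_{ij}\nabla U^j $$
are divergence free. Indeed, by a) we may apply the chain rule, first to $G+\epsilon I$ and then letting $\epsilon\to0$. At a point where $G=I$, it gives $\dv X_i=-\tr\Hess U^i=0$, and the general case follows by a linear change of $U$.

Hence $U_*(\sqrt{\det G}\,m)$ has zero distributional gradient on a Euclidean ball containing $U(B')$, and is a constant multiple of Lebesgue measure there. Blowing up at a typical point, where $\Theta=1$, $G$ is approximately continuous and $a_U(B_t)\to0$, shows that the constant is $1$. In particular, the image is dense and closed in that ball. Finally, $\dv X_i=0$ gives $\p_if=(G^{-1})_{ij}\la\nabla f,\nabla U^j\ra$ in the sense of distributions.

c) By the Poincar\'e inequality, $(\la\nabla f,\nabla U^i\ra)_i$ is within $C(\nu_f(B)+a)^{1/2}$ of a constant $\xi$ in $L^2$. The gradients $\nabla U^i$ form a uniformly nondegenerate basis outside a set of measure $\ls a$. This proves the estimate in $L^2$, and the gradient estimate makes it pointwise.
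\end{proof}

By c), a harmonic map $u$ with small $a_u$ can be completed to a chart by adding two linear combinations of an optimal chart. On a smaller ball, the new chart satisfies $a_U\ls a(B)+a_u(B)$.

For a suitable $q$, put $\mathcal E=|h||\Hess U|\lambda^{-q}$. Harmonicity reads $\p_j(G^{ij}/\sqrt{\det G})=0$, and so
\be\label{eq-gauge}
\p_jh^{ij}-\tfrac12\p_i\tr h=O(\mathcal E),\qquad \int\mathcal E\,dm\ls\sqrt a\,\Big(\int|h|^2dm+\Psi a\Big)^{1/2}.
\ee

\begin{lma}\label{lem-inv}
If $(u,\tilde w,\tilde w')$ is another chart on $B$, then both charts give the same value of $\m_u(\phi)$ for $\phi$ supported in $B'$.
\end{lma}

\begin{proof}
First rotate $e_{n-1},e_n$ through a real-valued angle $\alpha\in W^{1,3/2}$. The product rule shows that $Z$ changes by
\be\label{eq-rot}
-2\big(e_n(\alpha)e_{n-1}-e_{n-1}(\alpha)e_n\big).
\ee
The vectors $e_{n-1},e_n$ span the plane of $\p_{n-1},\p_n$, and
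$$ e_{n-1}\wedge e_n=(\det G/\det G_u)^{1/2}\,\p_{n-1}\wedge\p_n . $$
Therefore $\m_u(\phi)$ changes by
$$ 2\int(\p_{n-1}\phi\,\p_n\alpha-\p_n\phi\,\p_{n-1}\alpha)\,dx=0 . $$

It remains to see that the two frames differ by such a rotation. Lower triangular changes of a chart with positive diagonal do not affect its frame, so we may normalize both charts. By Lemma \ref{lem-coord} c), $\nabla\tilde w$ is close to $\cos\gamma\,\nabla w+\sin\gamma\,\nabla w'$ for a constant $\gamma$. Passing through a few constant rotations of $(w,w')$, we may assume $|\gamma|\le\pi/4$. Then $(u,(1-t)w+t\tilde w,w')$ is a chart for every $t\in[0,1]$.

Lemma \ref{lem-coord} a) applies to all these charts at once, with $M$ formed from all the Hessians. Thus the segment joining the projections of $\nabla w$ and $\nabla\tilde w$ to the slice stays at distance at least $c(1+M)^{-\Psi}$ from $0$. The angle $\alpha\in(-\pi,\pi)$ between them is consequently well defined, and belongs to $W^{1,3/2}$ by the chain rule. The sign of the last frame vector does not affect $Z$.
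\end{proof}

Let $a'_U(B)$ denote the sum of the $n-1$ smallest eigenvalues of $r^{2-n}G_B^{-1}\nu(B)$.

\begin{lma}\label{lem-blow}
Fix a small $t>0$ and $\eta>0$. If $\delta$ is small, then:
\begin{itemize}
\item[a)] $\nu_U(B_t(y))\le Ct^{n-2}a$ for $y\in B'$.
\item[b)] $\nu_U(tB)\le Ct^na+C_t\,a'_U(B)$.
\item[c)] There is a chart $V=(u,\tilde w,\tilde w')$ on $B'$ with $\nu_V(B')\le Ca$ and
$$ \int_{B'}|G_V-(G_V)_{B'}|^2dm\le\eta a+C_\eta\nu_u(B). $$
\end{itemize}
Here $C$ is independent of $t$ and $\eta$.
\end{lma}

\begin{proof}
We argue by contradiction along a sequence with $\delta\to0$, working in the coordinates $x=U$. After passing to a subsequence, $\nu/a$ converges weakly to a nonnegative matrix of measures $\nu_\infty$. By \eqref{eq-sob} and Lemma \ref{lem-coord}, $h/\sqrt a$ converges to a matrix $H$, weakly in $W^{1,3/2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$. Since $\Delta h$ has mass $\ls a$, the limit $H$ is harmonic, with uniform interior bounds. By \eqref{eq-gauge}, $\p_jH^{ij}=\frac12\p_i\tr H$.

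For a test function $\psi$, we have $\Delta\psi=G^{kl}\p_k\p_l\psi$. Hence
$$ \int\psi\,d\nu^{ij}=\frac12\int h^{ij}G^{kl}\p_k\p_l\psi\,dm+2\kappa\int\psi\, G^{ij}dm . $$
Take $\psi=\p_i\phi$ and form the combination $\nu^{ij}-\frac12\delta^{ij}\tr\nu$. The terms linear in $h$ cancel, because
$$ \int\big(G^{ij}-\sqrt{\det G}\,\delta^{ij}\big)\,\p_i\p_k\p_k\phi\,dm=0 $$
and $G-\sqrt{\det G}\,I=h-\frac12(\tr h)I+O(|h|^2)$. Divide by $a$ and pass to the limit. The $\kappa$ terms integrate to zero, and what remains is a quadratic expression in $H$ paired with third derivatives of $\phi$. We obtain the Bianchi identity
\be\label{eq-bianchi}
\big|\dv\big(\nu_\infty-\tfrac12(\tr\nu_\infty)I\big)\big|\le C
\ee
on interior balls.

a) Center the coordinates at the limit of $y$, and test \eqref{eq-bianchi} with $\chi(|x|/t)\,x$, for a nonincreasing cutoff $\chi$. With $N(t)=\int\chi(|x|/t)\,d\tr\nu_\infty$, the inequality $\nu_\infty(x,x)\ge0$ gives $tN'-(n-2)N\ge-Ct^{n+1}$. So $N(t)\ls t^{n-2}$, which proves a).

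b) If b) fails for every $C_t$, we may assume $a'_U/a\to0$. Then $\nu_\infty=\sigma\, e\otimes e$ for a fixed unit vector $e$ and a scalar measure $\sigma$. The matrix $e\otimes e-\frac12I$ is invertible, so \eqref{eq-bianchi} bounds $\nabla\sigma$. Thus $\sigma$ has bounded density, a contradiction if $C$ is large.

c) Here we may assume $\nu_u(B)/a\to0$. The weak limit of $\Hess U^k(\nabla U^i,\nabla U^j)/\sqrt a$ is
$$ A^k_{ij}=\tfrac12(\p_iH^{jk}+\p_jH^{ik}-\p_kH^{ij}). $$
It is trace free in $i,j$, and vanishes for $k\le n-2$. The tensor $\p_iA^k_{jl}-\p_jA^k_{il}$ is the linearized curvature of $H$, and has the usual symmetries. It vanishes if any index is at most $n-2$. Its only remaining component is a multiple of $\p_i\p_jH^{ij}-\p_k\p_k\tr H$, which is zero.

Hence $A^k_{ij}=\p_i\p_j\xi^k$ for a Euclidean harmonic map $\xi$ with $\xi^k=0$ for $k\le n-2$, and $H^{ij}-\p_i\xi^j-\p_j\xi^i$ is constant. Let $\hat\xi$ be the harmonic replacement of $\xi\circ U$ on a ball between $B'$ and $B$. Since $\Delta(\xi\circ U)=h^{ij}\p_i\p_j\xi\to0$ in $L^2$, we have $\hat\xi-\xi\circ U\to0$ in $H^{1,2}$. For $V=U-\sqrt a\,\hat\xi$, the matrix $G_V$ is therefore within $o(\sqrt a)$ of a constant in $L^2(B')$. Also $\nu_V(B')\ls a$ by \eqref{eq-cacc}. This is a contradiction.
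\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-flux}]
Existence and independence of the extension were proved above. Take $r=1$ and normalize the chart by a lower triangular matrix. This multiplies $\m_u$ by a positive constant comparable to $1$.

We have $e_i=E_{ij}(G)\p_j$ with $E^{T}E=G$. Thus $E=I+\frac12h+S+O(|h|^2)$, where $S$ is antisymmetric and linear in $h$. By \eqref{eq-gauge},
$$ \dv e_i=\tfrac12\p_jh^{ij}+\p_jS_{ij}-\tfrac12\p_i\tr h+O(\mathcal E)=-\tfrac14\p_i\tr h+\p_jS_{ij}+O(\mathcal E). $$
Since $\int\p_i\phi\,\p_jS_{ij}\,dx=0$, we obtain
\be\label{eq-adm}
\begin{split}
\m_u(\phi)&=\int\p_i\phi\,(\p_jh^{ij}-\p_i\tr h)\,dx+O\Big(K\int\mathcal E\,dm\Big)\\
&=\int\phi\,d\nu_U+O\Big(\kappa+K\int\mathcal E\,dm\Big).
\end{split}
\ee
The first integral is the ADM flux of the metric $G^{-1}$, to first order. Part a) follows from \eqref{eq-gauge}. For b), apply \eqref{eq-adm} to the chart of Lemma \ref{lem-blow} c), with a smaller $\eta$. Then use \eqref{eq-gauge}, Young's inequality, and $\kappa\ls a_u$.
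\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-vol}]
By scaling and covering, it suffices to show $\int_B\theta(y,1)\,dm\ls a(LB)$ when $r=1$. Use an optimal normalized chart on $LB$, write $a=a(LB)$, and put $k=G^{-1}-I$. Choose a smooth nonincreasing $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$. Let $W(y)=\int\chi(d(y,z)^2)\,dm(z)$, and let $W_0$ be its Euclidean value. Monotonicity of $\theta$ gives
$$ \theta(y,1)\ls W_0-W(y)+C\kappa . $$
Apply Lemma \ref{lem-coord} b) to the distance functions from a countable dense set. For almost all $y,\xi$, this gives
$$ d(y,y+\xi)^2\le|\xi|^2+\ell,\qquad\ell=\int_0^1k(y+t\xi)(\xi,\xi)\,dt . $$
Insert this in $W$, restrict to $|\xi|\le3$, and expand $\chi(|\xi|^2+\ell)\sqrt{\det(I+k)}$ to first order. Then integrate against a smooth cutoff $\psi(y)\,dy$ with $\psi=1$ on $B$. By Fubini's theorem and Lemma \ref{lem-coord} a), the quadratic errors are $O(a)$. Hence
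$$ \int\psi\,(W-W_0)\,dy\ge\int\la k,\psi*Q\ra\,dx-Ca, $$
where
$$ Q=\tfrac12\chi(|x|^2)I+\beta(|x|^2)\,x\otimes x,\qquad\beta(\sigma)=\tfrac12\sigma^{-\frac{n+1}2}\int_\sigma^\infty t^{\frac{n-1}2}\chi'(t)\,dt . $$
Solve $4F''=\beta$ with $F=0$ on $[4,\infty)$, and set $f=F(|x|^2)$. Since $\sigma\beta'+\frac{n+1}2\beta=-\frac12\chi'$, differentiation gives
$$ Q_{ij}=\p_i\p_jf-\delta_{ij}\p_k\p_kf . $$
This also holds distributionally, because the second derivatives of $f$ are $O(|x|^{1-n})$. So $\int\la k,\psi*Q\ra\,dx$ is, up to $O(a)$, the ADM flux in \eqref{eq-adm} with the smooth test function $\psi*f$. It is therefore $O(a)$.

We conclude that $\int_B\theta(y,1)\,dy\ls a$. The measure $dm$ is comparable to $dy$ outside a set of $m$-measure $\ls a$.
\end{proof}

\section{Summation of the flux}

The error $\eta\,a(LB)$ in Proposition \ref{prop-flux} involves a larger ball than the main term. The following lemma allows us to absorb it.

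\begin{lma}\label{lem-glue}
Fix $\rho\in(0,1)$. If $B$ is $\delta$-regular and $\delta$ is small, then
$$ a(B)\le C_\rho\sup_{y\in LB}a(B_{\rho r}(y)), $$
where $L$ is independent of $\rho$.
\end{lma}

\begin{proof}
Take $r=1$, denote the supremum by $a_*$, and let constants depend on $\rho$. Use any normalized chart $U_0$ on $LB$ to place a cubical lattice of mesh $\rho/(100n)$ in a coordinate cube containing $3B$. For each lattice point $z$, take an optimal chart $V_z$ on $B_\rho(z)$. By Lemma \ref{lem-coord} c), an affine change makes it $\Psi$-close to $U_0$ on $B_{\rho/2}(z)$.

If $d(z,z')\le\rho/10$, the same lemma gives an affine map $g_{zz'}$, close to the identity, such that $V_z-g_{zz'}V_{z'}$ and its gradient are $O(\sqrt{a_*})$ on $B_{\rho/4}(z)$. The composition of these maps around a triangle differs from the identity by $O(\sqrt{a_*})$.

Change the $V_z$ by affine maps so that $g_{zz'}$ is the identity along a spanning tree. Every other edge closes a loop that can be filled by boundedly many triangles. So all $g_{zz'}$ are now within $O(\sqrt{a_*})$ of the identity.

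Let $F=\sum\chi_zV_z$ for a Lipschitz partition of unity. Then $\nabla(F-V_z)=O(\sqrt{a_*})$ on the support of $\chi_z$. Let $U$ be the harmonic replacement of $F$ on $2B$. Since each $V_z$ is harmonic,
$$ \int|\nabla(U-F)|^2=-\sum_z\int\la\nabla(F-V_z),\nabla(\chi_z(U-F))\ra . $$
Thus $\int|\nabla(U-F)|^2\ls a_*$. Applying \eqref{eq-cacc} to $U=V_z+(U-V_z)$ gives $\nu_U(B)\ls a_*$, and $(G_U)_B$ is close to $I$.
\end{proof}

Let $\varrho$ be a positive $\frac12$-Lipschitz function, and let $c_1$ be a small constant. A \emph{Whitney cover} consists of balls $B_j=B_{r_j}(y_j)$, with $r_j=c_1\varrho(y_j)$, such that the $\frac1{10}B_j$ cover and the $\frac1{100}B_j$ are disjoint. Fix a partition of unity $\psi_j$, supported in $2B_j$, with $\psi_j\ge c$ on $B_j$ and $r_j|\nabla\psi_j|\ls1$.

Let $L_0$ be the dilation factor in Proposition \ref{prop-flux}. Write $k\sim j$ if $B_k$ meets $L_1B_j$, where $L_1\gg L_0$ is fixed. We take $c_1$ so small that the balls $10L_1B_j$ have bounded overlap, and comparable radii when they meet. If $L_1B_j$ is regular, Lemma \ref{lem-glue} gives
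\be\label{eq-neigh}
a(L_0B_j)\ls\sum_{k\sim j}a(B_k).
\ee

\begin{prop}\label{prop-sum}
Let $I$ be a finite set of indices, and let $u$ be harmonic on $\bigcup_{j\in I}L_1B_j$. Suppose that for each $j\in I$ the ball $L_1B_j$ is $\delta$-regular and $u$ satisfies the hypotheses of Proposition \ref{prop-flux} for $B_j$. Let $\p I$ be the set of $k\notin I$ with $k\sim j$ for some $j\in I$. If $\delta$ is small, then
$$ c\sum_{j\in I}a(B_j)r_j^{n-2}\le\sum_{j\in I}\m_u(\psi_j)+C\nu_u\Big(\bigcup_{j\in I}L_0B_j\Big)+C\sum_{k\in\p I}a(B_k)r_k^{n-2}. $$
\end{prop}

\begin{proof}
Proposition \ref{prop-flux} b) gives
$$ \m_u(\psi_j)\ge c\,a(B_j)r_j^{n-2}-C\eta\,a(L_0B_j)r_j^{n-2}-C_\eta\nu_u(L_0B_j). $$
Sum over $I$, use \eqref{eq-neigh}, and choose $\eta$ small.
\end{proof}

\section{Volume deficit of an almost Euclidean ball}

Fix $s>0$, and define
$$ \mu=s^{-2}\,\theta(\cdot,c_0s)\,m . $$
Our goal is to bound $\mu$ independently of $s$.

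\begin{prop}\label{prop-small}
There is $\delta_0=\delta_0(n)$ such that every $\delta_0$-regular ball $B$ of radius $r\ge s$ satisfies $\mu(B)\ls a(4B)\,r^{n-2}$.
\end{prop}

Fix a $\delta$-regular ball $B_*$. Let $\Lambda$ be the supremum of $\mu(B)/(a(4B)r^{n-2})$ over all balls with $r\ge s$ and $4B\subset4B_*$. It is finite, because $a(4B)\ge\kappa r^2$. We will show that $\Lambda\ls1+\Psi\Lambda$.

\vspace{.2cm}
\noindent{\bf Setting}: After rescaling, $s\le1$ and $B_L(p)\subset4B_*$. Let $U=(u,w,w')$ be a normalized chart on $B_L(p)$, and put $a_0=\nu_U(B_L(p))\le\Psi$. Let $f$ be either $u$ or $U$. For a small fixed $\tau>0$, define
$$ \varrho(y)=\inf\{r+\tfrac12d(x,y):\ x\in B_1(p),\ s\le r\le1,\ P_f(x,r)\le\tau\}. $$
This function is $\frac12$-Lipschitz, and $\varrho(y)\ge\max\{s,\frac12(d(y,p)-1)\}$. By \eqref{eq-nondeg} and \eqref{eq-transf}, the average of $G_f$ lies between $\frac12I$ and $2I$ on all balls $B_t(y)$ with $t\ge c\varrho(y)$ that occur below. On these balls, $a_f(B)$ is comparable to $r^{2-n}\nu_f(B)$. Write $\tilde a=a+a_f$.

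For each dyadic $r$, choose a maximal $r/4$-separated set. Let $\T$ be the finite family of balls $B_r(z)$, centered at these points, with $\varrho(z)\le r\le1$. A fixed dilate of a ball in $\T$ lies in a ball of $\T$ of comparable radius, unless that radius exceeds $1$. Thus dilations can be removed from sums over $\T$, at the cost of a constant and of boundedly many terms of unit scale.

\vspace{.2cm}
Take a Whitney cover for $\varrho$, and let $I$ consist of the indices with $y_j$ in a fixed large ball about $p$. The balls in $\p I$ have unit scale. The sum $\sum_I\m_u(\psi_j)=\m_u(\sum_I\psi_j)$ can be evaluated in the single chart $U$, and is $O(a_0)$ by \eqref{eq-adm}. So Proposition \ref{prop-sum} gives
\be\label{eq-total}
\sum_{j\in I}\tilde a(B_j)r_j^{n-2}\ls a_0 .
\ee

\begin{lma}\label{lem-carl}
$\displaystyle\sum_{B\in\T}\tilde a(B)\,b(B)\,r_B^{n-2}\le\Psi a_0$.
\end{lma}

\begin{proof}
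By \eqref{eq-total}, the measure
$$ \sigma=\nu_f+\sum_{j\in I}\tilde a(B_j)\,r_j^{n-2}\,\frac{m|_{B_j}}{m(B_j)} $$
has mass $\ls a_0$. Fix $B\in\T$. We choose small constants $\rho,\eta,\rho'$, in this order. Let $Y\subset LB$ be the set of Lemma \ref{lem-cone}, with $\rho'$ in place of $\rho$. Choose $0\le\phi\le1$ with $r|\nabla\phi|\ls\rho^{-1}$ such that $\phi$ is supported in $2B$, vanishes within $\rho r$ of $Y$, and equals $1$ on $B$ outside the $2\rho r$-neighborhood of $Y$.

Let $V$ be the chart of Proposition \ref{prop-flux} b). By Lemmas \ref{lem-cone} and \ref{lem-blow} a), the part of $B$ in that neighborhood has $\nu_V$-measure $\ls\rho\,\tilde a(LB)r^{n-2}$. Since $\nu_V(B)\ge c\,a(B)r^{n-2}$, we obtain
\be\label{eq-c1}
a(B)\ls r^{2-n}|\m_u(\phi)|+(\rho+\eta/\rho)\,\tilde a(LB)+C_\eta\rho^{-1}a_f(LB).
\ee
The same two lemmas, applied to a chart extending $f$, give
\be\label{eq-c2}
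a_f(LB)\ls r^{2-n}\nu_f(LB\setminus Y)+\rho'\,\tilde a(L^2B).
\ee
Next, write $\phi=\sum_j\phi\psi_j$. Proposition \ref{prop-flux} a) and \eqref{eq-neigh} give
$$ |\m_u(\phi)|\ls\rho^{-1}\sum_k\tilde a(B_k)r_k^{n-2}, $$
where $k\sim j$ for some $j$ with $\phi\psi_j\ne0$. These balls $B_k$ lie in $LB$. If $r_k\le c\rho r$, then $B_k$ misses $Y$. Otherwise $m(Y)\ls\rho'^3r^n$ is less than $\frac12m(B_k)$, provided $\rho'$ is small. Hence
\be\label{eq-c3}
|\m_u(\phi)|\ls\rho^{-1}\sigma(LB\setminus Y).
\ee
For any $\epsilon>0$, a suitable choice of constants in \eqref{eq-c1}--\eqref{eq-c3} yields
$$ \tilde a(B)\le C_\epsilon r^{2-n}\sigma(LB\setminus Y)+\epsilon\,\tilde a(L^2B). $$
Multiply by $b(B)r^{n-2}$ and use the definition of $Y$:
$$ \tilde a(B)b(B)r^{n-2}\le C_\epsilon\int_{LB}D(y,10Lr)\,d\sigma+C\epsilon\,\tilde a(L^2B)\,b(L^2B)\,r^{n-2}. $$
Sum over $\T$. For a small fixed $\epsilon$, the last term is absorbed, up to $Ca_0^2$. By \eqref{eq-sumD}, the integrals add up to at most $\Psi a_0$.
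\end{proof}

Given $\zeta\in(0,\frac12)$, call $y\in B$ \emph{deep in $B$} if $(G_U)_B^{-1}G_U(y)$ has at least two eigenvalues that are at most $\zeta$. Let $B^\zeta$ be the set of these points.

\begin{lma}\label{lem-deep}
Given $\eta>0$, there is $\zeta>0$ such that, for small $\delta$ and $B\in\T$,
$$ \nu_u(B^\zeta)\le\eta\,\nu_u(8B)+C_\eta\, b(8B)\,r^{n-2}. $$
\end{lma}

\begin{proof}
Rescale so that $r=1$. Let $u'$ be an optimal normalized map for $b(8B)$. Write a component of $u$ as $\xi\cdot u'+z$, where $\nabla z$ is orthogonal to each component of $\nabla u'$ in $L^2(8B)$. Both $|\xi|$ and $\fint_{8B}|\nabla z|^2$ are bounded. By \eqref{eq-cacc}, it suffices to prove the estimate for $z$, and we may normalize $\fint_{8B}|\nabla z|^2=1$.

For any normalized harmonic map $F$ on $8B$ with $a_F\le1$, use \eqref{eq-cacc} with $\psi$ equal to a cutoff times $\min\{|G_F-I|/t,1\}$. Together with \eqref{eq-sob}, this gives
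\be\label{eq-cap}
\nu_z\big(B\cap\{|G_F-I|\ge t\}\big)\ls t^{-2}a_F(8B).
\ee

\vspace{.1cm}
\noindent{\bf Case 1}. $\nu_z(8B)\ge\zeta$. Apply \eqref{eq-cap} to the normalization of $U$. By \eqref{eq-transf}, $\nu_z(B^\zeta)\le\Psi\le\eta\,\nu_z(8B)$.

\vspace{.1cm}
\noindent{\bf Case 2}. $\nu_z(8B)<\zeta$. Let $G'$ be the Gram matrix of $(u',z)$. By \eqref{eq-sob}, $G'\le(1+C\sqrt\zeta)I$. Hence, wherever $|G_{u'}-I|\le\zeta$, the entries $\la\nabla u'^i,\nabla z\ra$ are $O(\zeta^{1/4})$.

By Lemma \ref{lem-coord} c), $(u',z)$ equals $n-1$ almost orthonormal combinations of the normalized $U$, up to gradient error $O(\sqrt\zeta)$. At a deep point, their span meets the two-dimensional small eigenspace. So $G'$ has an eigenvalue $O(\zeta)$ there. It follows that
\be\label{eq-incl}
B^\zeta\subset\{|G_{u'}-I|>\zeta\}\cup\{|\nabla z|^2\le C\zeta^{1/4}\}.
\ee
The first set has $\nu_z$-measure $\ls\zeta^{-2}b(8B)$, by \eqref{eq-cap}.

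For the second set, put $g=|\nabla z|^2$ and $F=((g+\epsilon)^{-1/2}-2)_+$. Since $\Hess z$ is trace free, $|\nabla g|^2\le4(1-\frac1n)g|\Hess z|^2$. Test the definition of $\nu_z$ with $\psi^2F$, where $\psi$ is a cutoff for $B$. This gives
$$ \int\psi^2F\,d\nu_z\le\Big(1-\frac1n\Big)\int\psi^2(F+2)\,d\nu_z+C\int_{2B\cap\{g<1/4\}}|\Hess z|\,dm+C\kappa . $$
By \eqref{eq-sob} and \eqref{eq-bochner}, both $m(2B\cap\{g<\frac14\})$ and $\kappa$ are $\ls\nu_z(8B)$. Hence $\int\psi^2F\,d\nu_z\ls\nu_z(8B)$. With $\epsilon=\zeta^{1/4}$, the second set in \eqref{eq-incl} has $\nu_z$-measure $\ls\zeta^{1/8}\nu_z(8B)$ in $B$. Choose $\zeta$ small.
\end{proof}

\begin{lma}\label{lem-hardy}
For $f=u$,
$$ E:=\sum_{B\in\T}a(B)\,\nu_u(B)\ls\nu_u(B_L(p))+\Psi a_0 . $$
\end{lma}

\begin{proof}
We claim that, for $\nu_u$-a.e.\ $y$,
\be\label{eq-shallow}
\sum_{B\in\T,\ y\in B\setminus B^\zeta}a(B)\le C_\zeta .
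\ee
Let $r$ be the largest radius in this sum, and let $G_t$ be the matrices of Lemma \ref{lem-mean} for $U$ at $y$. They are comparable to the averages of $G_U$ over $B_t(y)$, and converge to $G_U(y)$ as $t\to0$. Since $y$ is not deep, there is a hyperplane $\Pi\subset\R^n$ on which $G_U(y)\ge c\,\zeta G_r$. Lemma \ref{lem-mean} gives
$$ t\p_t\log\det(G_t|_\Pi)\ge c\,a'_U(B_{ct}(y)). $$
So the sum of $a'_U(B_t(y))$ over dyadic $t\le r$ is at most $C_\zeta$. By Lemma \ref{lem-blow} b), for a small fixed dyadic $\rho$,
$$ a_U(B_{\rho t}(y))\le\tfrac12a_U(B_t(y))+Ca'_U(B_t(y)). $$
Thus the sum of $a_U(B_t(y))$ is also at most $C_\zeta$. Since $a\le a_U$, this proves \eqref{eq-shallow}.

Now split each $B$ into $B\setminus B^\zeta$ and $B^\zeta$. By \eqref{eq-shallow} and Lemma \ref{lem-deep},
$$ E\le C_\zeta\nu_u(B_L(p))+C\eta E+C_\eta\sum_{B\in\T}a(B)\,b(8B)\,r_B^{n-2}. $$
Choose $\eta$ small and apply Lemma \ref{lem-carl}.
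\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-small}]
If $x\in B_1(p)$ and $P_f(x,s)\le\tau$, then $\varrho(x)=s$. Cover these points by balls of radius $s$ with bounded overlap. Proposition \ref{prop-vol}, Lemma \ref{lem-glue} and \eqref{eq-total} show that they have $\mu$-measure $\ls a_0$.

At any other point $x\in B_1(p)$, there is $r>s$ with $P_f(x,r)=\tau$, and $\varrho(x)\le r$. Hence $\sum_{B\in\T,\,x\in B}a_f(B)\ge c$. Integrating with respect to $\mu$ gives
\be\label{eq-cover}
\mu(B_1(p))\ls a_0+\sum_{B\in\T}a_f(B)\,\mu(B).
\ee
We use this twice.

First take $f=u$. The definition of $\Lambda$ and Lemma \ref{lem-hardy} give
$$ \mu(B_1(p))\ls a_0+\Lambda\big(\nu_u(B_L(p))+\Psi a_0\big). $$
We may choose $u$ optimal and complete it to a chart. After rescaling, every ball with $r\ge s$ and $LB\subset4B_*$ therefore satisfies
\be\label{eq-first}
\mu(B)\ls\big((1+\Psi\Lambda)\,a(LB)+\Lambda\, b(LB)\big)r^{n-2}.
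\ee

Next take $f=U$, on a larger ball, and insert \eqref{eq-first} in \eqref{eq-cover}. The terms containing $b$ add up to at most $\Psi\Lambda a_0$, by Lemma \ref{lem-carl}. For the other terms,
$$ \sum_{B\in\T}a_U(B)\,a(LB)\,r_B^{n-2}\ls\int\sum_{B\in\T,\ y\in LB}a_U(B)\;d\nu_U(y)\ls a_0 . $$
Here the inner sum is bounded because the smallest ball in it lies within a bounded multiple of its radius $r$ from a point $x$ with $P_U(x,r)\le\tau$. Choosing $U$ optimal, we conclude that
$$ \mu(B)\ls(1+\Psi\Lambda)\,a(LB)\,r^{n-2} $$
whenever $r\ge s$ and $LB\subset4B_*$.

Finally, cover any ball in the definition of $\Lambda$ by balls that are smaller by a factor $L$. If their radius would be less than $s$, use Proposition \ref{prop-vol} instead. We obtain $\Lambda\ls1+\Psi\Lambda$, so $\Lambda\ls1$ for small $\delta$.
\end{proof}

\section{Volume deficit near an edge}

We now remove the regularity assumption by induction on $\theta$. Constants may again depend on $v$. The absence of boundary enters through \cite[Theorem 1.6]{BNS}: a noncollapsed limit of $\RCD(K,n)$ spaces without boundary, with reference measure $\cH^n$, has no boundary.

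\vspace{.2cm}
\noindent{\bf Setting}: $X$ has no boundary and $\kappa\le\delta$. Let $\Lambda(t)$ be the supremum of $\mu(B)/r^{n-2}$ over balls with $r\ge s$ such that $\delta^{-1}B\subset B_1(p)$ and
$$ \theta(y,r/\delta)\le t\quad\text{for all }y\in\delta^{-1}B . $$
This supremum is finite. If $\delta\le\delta_0$, Proposition \ref{prop-small} gives $\Lambda(\delta)\ls1$.

\begin{prop}\label{prop-ind}
There are $\delta>0$ and $K$, depending only on $n$ and $v$, such that $\Lambda(t+\delta)\le K(1+\Lambda(t))$ for all $t\ge\delta$.
\end{prop}

Suppose instead that $\Lambda:=\Lambda(t+\delta)>K(1+\Lambda(t))$. We will choose small constants $c_1,\tau,\eta,\delta$, in this order, and then take $K$ large. Rescale a ball that almost attains the supremum to be $B_1(o)$, so that $\mu(B_1(o))\ge\Lambda/2$. By covering, every ball $B\subset B_L(o)$ satisfies
\be\label{eq-upper}
\mu(B)\ls\Lambda r^{n-2}.
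\ee
Call a ball $B$ with $r\le1$ and center in $B_1(o)$ \emph{heavy} if
$$ \mu(5B)\ge\eta\Lambda r^{n-2}. $$
Since $\mu\le s^{-2}m$ and $K$ is large, heavy balls have $r\ge\delta^{-4}s$. Put $\Pi_r=\{y:\theta(y,\delta r)>t-\delta\}$.

\begin{lma}\label{lem-heavy}
For each fixed $L$ there is $L'$ such that every heavy ball satisfies
\be\label{eq-heavy}
b(LB)\,r^{n-2}\le\frac{C_\eta}{\Lambda}\int_{5B\cap\Pi_r}D(y,L'r)\,d\mu .
\ee
Moreover, $LB$ is $\Psi r$-close to a ball in $\R^{n-2}\times C_\beta$, where $c\le\beta\le1-\delta_0/2$, and the edge passes within $6r$ of its center.
\end{lma}

\begin{proof}
If $y\in5B\setminus\Pi_r$, Bishop--Gromov gives $\theta(y',\delta r)\le t$ for $y'\in B_{\delta^3r}(y)$. So $B_{\delta^4r}(y)$ is admissible for $\Lambda(t)$. Hence
$$ \mu(5B\setminus\Pi_r)\le C_\delta\Lambda(t)r^{n-2}\le\tfrac14\eta\Lambda r^{n-2}. $$
Let $Y$ be the set of Lemma \ref{lem-cone} for $LB$. By \eqref{eq-upper}, $\mu(Y)\ls\rho\Lambda r^{n-2}$, which is at most $\frac14\eta\Lambda r^{n-2}$ for small $\rho$. Thus $(5B\cap\Pi_r)\setminus Y$ has measure at least $\frac12\eta\Lambda r^{n-2}$. This proves \eqref{eq-heavy}.

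At a point of $5B\cap\Pi_r$, the function $\theta$ varies by at most $2\delta$ between the scales $\delta r$ and $1/\delta$. By \eqref{eq-sumD} and \eqref{eq-heavy}, $b(LB)\le\Psi$. Any rescaled limit as $\delta\to0$ is therefore a cone without boundary that splits off $\R^{n-2}$. It must be $\R^{n-2}\times C_\beta$. If $\beta>1-\delta_0/2$, then $5B$ is $\delta_0$-regular, and Proposition \ref{prop-small} contradicts heaviness for large $K$.
\end{proof}

We transfer the edge of the model to $X$ by the approximation. At any fixed small fraction of the scale, edge points have $\theta\ge\delta_0/4$, while points away from the edge have $\theta\le\Psi$. Monotonicity of $\theta$ gives the following compatibility: \emph{where two such models overlap, the edge at the smaller scale lies within $\Psi r$ of the edge at the larger scale $r$}.

The ball $B_1(o)$ is heavy, so there is a normalized harmonic map $u:B_L(o)\to\R^{n-2}$ with $\nu_u(B_L(o))\le\Psi$. For $x\in B_1(o)$, let $r_x$ be the smallest dyadic $r\le1$ such that $P_u(x,r)\le\tau$ and $B_{r'}(x)$ is heavy for every dyadic $r'\in[r,1]$. The radius $1$ always qualifies. At the next scale, one of two things happens:
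\begin{itemize}
\item[i)] $B_{r_x/2}(x)$ is not heavy;
\item[ii)] $P_u(x,r_x/2)>\tau$.
\end{itemize}

\begin{lma}\label{lem-ii}
The points satisfying {\rm ii)} have $\mu$-measure at most $\Psi\Lambda$.
\end{lma}

\begin{proof}
Let $W_k$ be the $2^{-k}$-neighborhood of $\{x:r_x\le2^{-k}\}$. By Fubini's theorem and \eqref{eq-upper}, the measure in question is $\ls\tau^{-1}\Lambda\sum_{k\ge0}\nu_u(W_k)$. We show that this finite sum is at most $\Psi$.

Let $B=B_r(x)$, where $r=2^{-k}\ge r_x$, and let $u'$ be optimal for $b(100B)$. As in Lemma \ref{lem-deep}, decompose a component of $u$ as $\xi\cdot u'+z$, orthogonally on $100B$. The model does not split off $\R^{n-1}$ near its edge. By compactness, $a_{(u',z)}(100B)\ge c$ unless $z$ is constant. Since $a_{u'}\le\Psi$, this means
$$ \fint_{100B}|\nabla z|^2\ls r^{2-n}\nu_z(100B). $$
Fix a large integer $N$. By compatibility of the edges, $W_{k+N}\cap2B$ lies within $C2^{-N}r$ of the edge for $B$. A logarithmic cutoff of the distance to the edge, equal to $1$ on this set, has Dirichlet energy $\ls r^{n-2}/N$. So \eqref{eq-cacc} gives
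$$ \nu_u(W_{k+N}\cap2B)\ls N^{-1}\nu_u(100B)+b(100B)\,r^{n-2}. $$
Sum over a maximal $r$-separated set of such centers $x$, and then over $k$. Since $100B\subset W_{k-7}$ for $k\ge7$, the first term is absorbed for a large fixed $N$. The first $N$ scales contribute $\Psi$. By \eqref{eq-heavy}, the terms containing $b$ add up to at most
$$ \frac{C_\eta}{\Lambda}\int_{B_6(o)}\sum_{r:\ y\in\Pi_r}D(y,L'r)\,d\mu(y)\le C_\eta\delta . $$
The last inequality follows from \eqref{eq-sumD}, \eqref{eq-upper} and the definition of $\Pi_r$.
\end{proof}

Now put
$$ \varrho(y)=\inf_{x\in B_1(o)}\big(r_x+\tfrac12d(x,y)\big). $$
For $y\in B_{10}(o)$ and $\varrho(y)/2\le r\le20$, Lemma \ref{lem-heavy} supplies a model for $B_{Lr}(y)$, whose edge passes within $Cr$ of $y$. By \eqref{eq-nondeg}, as $\tau,\delta\to0$ the map $u$ approaches the projection onto the factor $\R^{n-2}$ of this model, up to an isometry.

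Take a Whitney cover for $\varrho$, and keep the balls centered in $B_5(o)$. Call $B_j$ \emph{axial} if $y_j$ lies within $\varrho(y_j)/1000$ of the edge at scale $\varrho(y_j)$. Let $T$ be the union of the axial balls.

Suppose $y,y'\in T$ are at distance $r\ge\frac12(\varrho(y)+\varrho(y'))$. By compatibility, both lie within $r/100$ of the edge at scale $r$. Hence $|u(y)-u(y')|\ge r/2$. Comparing volumes in $\R^{n-2}$, we find that, for $z_i\in T$ and $\varrho(z_i)\le t_i\le10$,
\be\label{eq-pack}
d(z_i,z_k)\ge\tfrac12(t_i+t_k)\ \text{ for all }i\ne k\quad\Longrightarrow\quad\sum_it_i^{n-2}\ls1 .
\ee
The constant is independent of $\eta$. Splitting the axial balls into boundedly many separated families gives, in particular,
\be\label{eq-axial}
\sum_{B_j\ \mathrm{axial}}r_j^{n-2}\ls1 .
\ee

\begin{lma}\label{lem-off}
$\mu(B_1(o)\setminus T)\ls1$.
\end{lma}

\begin{proof}
Let $I$ index the nonaxial balls centered in $B_4(o)$. For $j\in I\cup\p I$, the point $y_j$ is at distance at least $\varrho(y_j)/2000$ from the edge. If $c_1$, and then $\tau$ and $\delta$, are small, Sections 3--5 apply to $L_1B_j$ and $u$. Each ball in $\p I$ is axial, or lies near $\p B_4(o)$ and has unit scale. By \eqref{eq-axial},
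\be\label{eq-bdry}
\sum_{k\in\p I}r_k^{n-2}\ls1 .
\ee
We claim that $\sum_{j\in I}\m_u(\psi_j)\ls1$.

For $j\in I\cup\p I$, extend $u$ to a chart $(u,w_j,w_j')$ on $L_1B_j$, with $w_j$ approximating the linearization at $y_j$ of the distance to the edge. For small $c_1$, compatibility of the edges and the gradient estimate make $\nabla w_j$ and $\nabla w_k$ close on overlaps. As in Lemma \ref{lem-inv}, no convex combination of these gradients has zero projection to the slice.

So, at almost every point, the directions $e^{(k)}$ of these projections lie in an open half-plane. The angles $\alpha_{jk}\in(-\pi,\pi)$ from $e^{(j)}$ to $e^{(k)}$ belong to $W^{1,3/2}$, and satisfy $\alpha_{jk}+\alpha_{kl}=\alpha_{jl}$ in any one local orientation. Rotating $e^{(j)}$ through $\sum_k\psi_k\alpha_{jk}$ therefore gives a unit field $e$ independent of $j$.

Define $Z$ by \eqref{eq-flux}, with $e_{n-1}=e$. This vector field is defined on all of $\bigcup_{j\in I}2B_j$, since it does not depend on the sign of $e_n$. By \eqref{eq-rot} and Lemma \ref{lem-coord} a), $\int_{2B_j}|Z|\,dm\ls r_j^{n-1}$. By the first part of the proof of Lemma \ref{lem-inv}, $Z$ computes every $\m_u(\psi_j)$. Thus, with $\phi=\sum_{j\in I}\psi_j$,
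$$ \sum_{j\in I}\m_u(\psi_j)=-\int\sqrt{\det G_u}\,\la\nabla\phi,Z\ra\,dm\ls\sum_{k\in\p I}r_k^{n-2}, $$
because $\nabla\phi$ is supported in $\bigcup_{k\in\p I}2B_k$. The claim follows from \eqref{eq-bdry}.

Proposition \ref{prop-sum} now gives $\sum_{j\in I}a(B_j)r_j^{n-2}\ls1$. Since $r_j\ge s$, Proposition \ref{prop-small}, \eqref{eq-neigh} and \eqref{eq-bdry} give $\sum_{j\in I}\mu(B_j)\ls1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-ind}]
Among the points of $T\cap B_1(o)$ that satisfy i), choose a Vitali family: the balls $B_{r_x/2}(x)$ are disjoint, and their fivefold dilates cover. Since $r_x\ge\varrho(x)$, condition i) and \eqref{eq-pack} show that these points have $\mu$-measure $\ls\eta\Lambda$. Together with Lemmas \ref{lem-ii} and \ref{lem-off}, this gives
$$ \tfrac12\Lambda\le\mu(B_1(o))\le C+C\eta\Lambda+\Psi\Lambda . $$
Choosing $\eta$ and then $\delta$ small, we get $\Lambda\ls1$. This contradicts $\Lambda>K$ for large $K$.
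\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Bishop--Gromov, all balls of radius at most $1$ centered in $B_3(p)$ are uniformly noncollapsed. Rescale by a fixed factor so that $\kappa\le\delta$, and apply Proposition \ref{prop-ind} at most $1/\delta$ times around each point of $B_2(p)$. Since $\theta\le1$, we get $\mu(B)\ls r^{n-2}$ for all balls of a fixed small radius, uniformly for small $s$. Covering $B_2(p)$ and returning to the original scale gives
\be\label{eq-theta}
\int_{B_2(p)}\theta(x,r)\,d\cH^n\ls r^2
\ee
for small $r$. For the remaining $r\le1$, this bound is trivial. The integrand in \eqref{eq-main} is at most $\theta(x,r)+Cr^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-angle}]
Every tangent cone at $x$ is a metric cone over an $\RCD(n-2,n-1)$ space \cite{DG2,Ket}. Let $o$ be its vertex, and let $d(y,o)\le\frac12$. By Bishop--Gromov on the cross section, the distribution of the angle from $y$ is bounded above by its distribution on the round sphere. Since $B_1(y)\supset B_{1/2}(o)$, it follows that
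$$ \omega_n-\cH^n(B_1(y))\ge2^{-n}\omega_n(1-\Theta(x)). $$
By compactness and volume convergence, each $x\in B_1(p)$ therefore satisfies
\be\label{eq-local}
\int_{B_{r/2}(x)}\theta(y,r)\,d\cH^n(y)\ge c\,(1-\Theta(x))\,r^n
\ee
for all sufficiently small $r$.

Let $S_j=\{x\in B_1(p):2^{-j}<1-\Theta(x)\le2^{1-j}\}$. Let $S_{j,l}$ be the Borel subset on which \eqref{eq-local} holds for all $r\le1/l$. By \eqref{eq-theta}, an $r$-separated subset of $S_{j,l}$ has at most $C2^jr^{2-n}$ points. Thus $\cH^{n-2}(S_{j,l})$ is finite.

Choose compact sets $K_j\subset S_{j,l}$ for $j\le N$. They are a positive distance apart. If $N_j(r)$ is the number of points in a maximal $r$-separated subset of $K_j$, then \eqref{eq-theta} and \eqref{eq-local} give, for small $r$,
$$ \sum_{j\le N}2^{-j}N_j(r)\,r^{n-2}\ls1 . $$
Letting $r\to0$ yields $\sum_{j\le N}2^{-j}\cH^{n-2}(K_j)\ls1$. The theorem follows by inner regularity, on letting $l,N\to\infty$.
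\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} L. Ambrosio and S. Honda, {\sl Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. \textbf{177} (2018), 1--23.

\bibitem{BMS} E. Bru\`e, A. Mondino and D. Semola, {\sl The metric measure boundary of spaces with lower Ricci curvature bounds}, Geom. Funct. Anal. \textbf{33} (2023), 593--636.

\bibitem{BNS} E. Bru\`e, A. Naber and D. Semola, {\sl Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. \textbf{228} (2022), 777--891.

\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, {\sl Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. \textbf{193} (2021), 407--538.

\bibitem{DG1} G. De Philippis and N. Gigli, {\sl From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. \textbf{26} (2016), 1526--1587.

\bibitem{DG2} G. De Philippis and N. Gigli, {\sl Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. \textbf{5} (2018), 613--650.

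\bibitem{ENV} N. Edelen, A. Naber and D. Valtorta, {\sl Quantitative Reifenberg theorem for measures}, arXiv:1612.08052.

\bibitem{G1} N. Gigli, {\sl On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. \textbf{236} (2015).

\bibitem{G2} N. Gigli, {\sl Nonsmooth differential geometry}, Mem. Amer. Math. Soc. \textbf{251} (2018).

\bibitem{Han} B.-X. Han, {\sl Ricci tensor on $\RCD^*(K,N)$ spaces}, J. Geom. Anal. \textbf{28} (2018), 1295--1314.

\bibitem{HZ} T. Hao and J. Zhu, {\sl A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound}, arXiv:2609.06533.

\bibitem{HS} I. Holopainen and N. Shanmugalingam, {\sl Singular functions on metric measure spaces}, Collect. Math. \textbf{53} (2002), 313--332.

\bibitem{Jiang} R. Jiang, {\sl Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. \textbf{266} (2014), 1373--1394.

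\bibitem{JL} W. Jiang and G. Liu, {\sl An $L^1$ bound for Ricci curvature on K\"ahler manifolds}, arXiv:2610.28142.

\bibitem{JN} W. Jiang and A. Naber, {\sl $L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021), 107--222.

\bibitem{KLP} V. Kapovitch, A. Lytchak and A. Petrunin, {\sl Metric-measure boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. \textbf{23} (2021), 29--62.

\bibitem{Ket} C. Ketterer, {\sl Cones over metric measure spaces and the maximal diameter theorem}, J. Math. Pures Appl. \textbf{103} (2015), 1228--1275.

\bibitem{Miao19} P. Miao, {\sl Measuring mass via coordinate cubes}, Commun. Math. Phys. \textbf{379} (2020), 773--783.

\bibitem{MP} P. Miao and A. Piubello, {\sl Mass and Riemannian polyhedra}, arXiv:2101.02693.

\bibitem{MN} A. Mondino and A. Naber, {\sl Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. \textbf{21} (2019), 1809--1854.

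\bibitem{Naber} A. Naber, {\sl Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA \textbf{16} (2020), 104.

\bibitem{Pet1} A. Petrunin, {\sl An upper bound for the curvature integral}, St. Petersburg Math. J. \textbf{20} (2009), 255--265.

\bibitem{Pet2} A. Petrunin, {\sl Alexandrov meets Lott--Villani--Sturm}, M\"unster J. Math. \textbf{4} (2011), 53--64.

\bibitem{Raj} T. Rajala, {\sl Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations \textbf{44} (2012), 477--494.

\bibitem{Stern} D. Stern, {\sl Scalar curvature and harmonic maps to $S^1$}, arXiv:1908.09754.

\bibitem{Xu} G. Xu, {\sl Integral of scalar curvature under volume collapse}, arXiv:2609.10160.

\bibitem{ZZ} H.-C. Zhang and X.-P. Zhu, {\sl Ricci curvature on Alexandrov spaces and rigidity theorems}, Comm. Anal. Geom. \textbf{18} (2010), 503--553.

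\bibitem{Y1} {\sl Integral of scalar curvature under volume non-collapse}, preprint, arXiv:2612.20365.

\bibitem{Y2} {\sl Scalar curvature distribution, collapse and mixed tangent cones under lower Ricci bounds}, preprint, arXiv:2612.27162.

\bibitem{Y3} {\sl The noncollapsing Yau conjecture in dimension three}, preprint, arXiv:2612.20438.

\end{thebibliography}
\end{document}
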